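# Perverse filtrations, tubes, and the $P=W$ conjecture for all parabolic Higgs bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $P=W$ conjecture in intersection cohomology for every moduli space of tame parabolic Higgs bundles on a curve. The rank, genus, parabolic weights, residue eigenvalues and Jordan types are arbitrary, and nothing is assumed generic. For nilpotent residues we show that the identity is local on the Hitchin base. The character variety induces a mixed Hodge structure over every semialgebraic open subset of the base, and on every fiber, whose weight filtration is the perverse filtration.

## 0. Introduction

### 0.1. Perverse filtrations

Let $M$ be an irreducible variety of dimension $2r$ and $h:M\to A$ a projective morphism. We normalize $\mathrm{IC}_M$ to be $\mathbb Q$ in degree $0$ on the smooth locus, and put $K=Rh_*\mathrm{IC}_M$. For $O\subset A$ open in the classical topology, write $M_O=h^{-1}(O)$. The *perverse filtration* is
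$$P_kIH^d(M_O)=\mathrm{Im}\big(H^d(O,{}^{\mathfrak p}\tau_{\le k+r}K)\to H^d(O,K)\big).$$
It is defined in the same way on $IH^d_c(M_O)$ and on the stalks $K^d_b=H^d(M_b,\mathrm{IC}_M)$.

### 0.2. Moduli of parabolic Higgs bundles

Let $C$ be a smooth projective curve, $D\subset C$ a finite set, and $C^\circ=C\smallsetminus D$. A *type* $\tau$ of rank $n$ assigns to each $p\in D$ a finite set of pairs $(\alpha,\lambda)\in[0,1)\times\mathbb C$, and to each pair a partition. The sizes of the partitions at $p$ add up to $n$.

Let $M(\tau)$ be the reduced moduli space of semistable parabolic Higgs bundles $(E,\theta)$ of parabolic degree zero with the following local condition. The residue of $\theta$ on $\mathrm{gr}_\alpha E_p$ lies in the closure of the conjugacy class whose Jordan type at the eigenvalue $\lambda$ is the partition attached to $(\alpha,\lambda)$. The Hitchin map
$$h:M(\tau)\to A=\bigoplus_{i=1}^nH^0\big(C,K_C(D)^{\otimes i}\big)$$
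is projective [Yo].

Let $X(\tau)$ be the reduced moduli space of semistable filtered local systems of degree zero, with the analogous condition on the graded local monodromy. Here the pair $(\alpha,\lambda)$ is replaced by
$$\text{weight }-2\,\mathrm{Re}\,\lambda,\qquad\text{eigenvalue }\exp(-2\pi i\alpha+4\pi\,\mathrm{Im}\,\lambda).\tag{1}$$
If all $\lambda$ are imaginary, the filtrations are trivial and
$$X(\tau)=\Big\{(A_i,B_i,U_p)\in \mathrm{GL}_n^{2g}\times\prod_{p\in D}\overline{\mathcal C}_p:\ \prod_i[A_i,B_i]\prod_pU_p=1\Big\}/\!\!/\mathrm{GL}_n.\tag{2}$$
Every tuple of conjugacy classes $\mathcal C_p$ occurs in this way. Simpson's correspondence [Si1] is a homeomorphism $\Psi:M(\tau)\to X(\tau)$; see Proposition 2.5.

### 0.3. The $P=W$ conjecture

The conjecture of de Cataldo, Hausel and Migliorini [dCHM] compares the perverse filtration of $h$ with the weight filtration of the character variety. Shen and Zhang [SZ] proved it for five families of smooth parabolic moduli spaces in genus $0$ and $1$. We prove it for all types.

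**Theorem 0.1.** *Let $\tau$ be any type, $M$ an irreducible component of $M(\tau)$, and $X=\Psi(M)$. Then $\dim M$ is even, and for all $k$,*
$$P_kIH^*(M)=W_{2k}IH^*(X)=W_{2k+1}IH^*(X).$$

For smooth $M$ this is an identity in ordinary cohomology. The theorem includes the varieties (2) that contain reducible representations, for instance those with unipotent local monodromy. It also includes the non-affine moduli spaces of filtered local systems.

### 0.4. Localization on the Hitchin base

Suppose that all $\lambda$ vanish. Equivalently, $X(\tau)$ is a variety (2) for classes whose eigenvalues have modulus one. Then $\mathbb C^*$ acts on $M$ and $A$ by scaling $\theta$. Identify $X$ with $M$. For $O\subset A$ open and $\epsilon<1$, consider the *tube*
$$\Theta(O,\epsilon)=\{(x,t)\in X\times\mathbb C^*:\ |t|<\epsilon,\ R^{-1}\cdot h(x)\in O\},\qquad R=-\log|t|.\tag{3}$$
It is homeomorphic to the product of $M_O$ with a punctured disc.

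We show that tubes are approximated by punctured neighborhoods of algebraic subsets in degenerations of $X$. Such neighborhoods carry mixed Hodge structures. In the limit we obtain *Betti mixed Hodge structures* on $IH^*(M_O)$, $IH_c^*(M_O)$ and $K_b^*$ (Section 1.3). They are functorial in $O$ and compatible with duality. For $O=A$ they are the usual mixed Hodge structures of $X$.

**Theorem 0.2.** *Suppose that all $\lambda$ vanish. For every semialgebraic open set $O\subset A$ and every $b\in A$, the Betti weight filtration satisfies*
$$P_k=W_{2k}=W_{2k+1}\quad\text{on}\quad IH^*(M_O),\quad IH^*_c(M_O),\quad H^*(M_b,\mathrm{IC}_M).$$

For example, $H^d$ of a general Hitchin fiber has Betti weight $2d$, as for an algebraic torus. In Section 3.6 we also obtain Theorem 0.1 with fixed determinant, and Theorem 0.2 for every connected reductive group on a compact curve of genus at least two. We do not treat irregular singularities, or general reductive groups on punctured curves.

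### 0.5. Relation to other work

For compact curves and coprime rank and degree, $P=W$ was proved in [MS], [HMMS] and [MSY]. The fixed determinant case was completed in [OAI]. The paper [HMMS] also covers full flags with generic stability.

The strongest parabolic result we know is due to Su [Su]. It treats all connected reductive groups and all Jordan types, but requires generic eigenvalues, so that every representation is irreducible. Theorem 0.1 removes this hypothesis for $\mathrm{GL}_n$. The formulation in intersection cohomology is [dCMa, Question 4.1.7]. Felisetti and Mauri [FM] proved it for compact curves of genus one, and in genus two and rank two. We do not know of an earlier form of Theorem 0.2. We use none of these cases of $P=W$, and no generation by tautological classes.

Several ingredients have precedents.

- Condition (C) below was proved by Huang and Su [HS, Theorem B(1)] for compact curves and for generic local monodromy; see [DDW] for rank two. We prove it for all types by a different argument. It builds on the limits of Parreau [Pa] and the WKB analysis of [KNPS]. Sharper estimates than our Lemma 2.2 are studied in [Mo2, SS].
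- Section 1.3 combines mixed Hodge structures on links [DS] with Berkovich's view of degenerations [Be].
- Section 1.4 is a piecewise linear analogue of [dCMi], using the basic sets of [GM].
- The Clifford algebra argument in Section 1.5 is a form of Ngô's freeness theorem [Ng].
- Deformations to nilpotent residues appear in [HMMS, HS]. Our Lemma 3.2 is analogous to Namikawa's local triviality of Poisson deformations [Na].

### 0.6. Conventions

Varieties are complex and quasi-projective, and coefficients are rational. We use Saito's theory [Sa1, Sa2] freely. Intersection complexes are topological invariants [GM]. So are irreducible components, which are the closures of the connected components of the topological manifold locus. To construct the moduli spaces by GIT, one replaces real weights by nearby rational weights with the same stability condition.

## 1. A criterion for $P=W$

### 1.1. Overview

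Let $A$ be a complex vector space with a linear $\mathbb C^*$-action of positive weights, and put $\hat A=A\cup\{\infty\}$. Let $h:M\to A$ be a projective morphism from an irreducible variety, equivariant for a continuous action of $\mathbb R_{>0}$ on $M$. Fix a variety $X$ and a homeomorphism $X\cong M$. Consider three conditions.

**(A)** $M$ is homeomorphic to an affine variety.

**(B)** Let $Z\subset h(M)$ be an irreducible subvariety and $b\in Z$ a general point. For some neighborhood $O\subset A$ of $b$, a compact torus $T$ acts continuously on $M_O$, preserving the fibers of $h$. Every irreducible component of $M_b$ contains an orbit which is a projective subvariety of dimension at least $\dim Z$.

**(C)** Along any ultrafilter of pairs $(x,R)\in X\times\mathbb R_{>0}$ with $R\to\infty$, the point $\lim R^{-1}\cdot h(x)\in\hat A$ depends only on the numbers
$$v(f)=\lim|f(x)|^{1/R}\in[0,\infty],\qquad f\in\mathcal O(X).$$

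**Theorem 1.1.** *If (A), (B) and (C) hold, then the conclusions of Theorems 0.1 and 0.2 hold for $M$ and $X$.*

We assume these conditions throughout Section 1. Fix an ample class $\ell$ on $M$. Fix an algebraic Whitney stratification of $A$, with connected strata, for which $K$ and $Rh_*\mathbb Q$ are constructible.

### 1.2. Fibers

Put $r=\dim h(M)$.

**Lemma 1.2.**

1. *We have $\dim M=2r$, and all fibers of $h$ have dimension at most $r$.*
2. *A general fiber over $h(M)$ is a disjoint union of real $2r$-tori, and $M$ is a topological manifold along it.*
3. *For all $b$ and all $d\ge2r$, the map $H^d(M_b,\mathbb Q)\to K_b^d$ is surjective.*

*Proof.* Let $S\subset M$ be a closed subset which is algebraic both in $M$ and in the affine variety of (A). Then $S$ has no homology above degree $\dim S$. A projective subvariety of dimension $e$ has a fundamental class on which $\ell^e$ is nonzero. Hence
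$$2\dim(S\cap M_b)\le\dim S.\tag{4}$$
Taking $S=M$ bounds the fiber dimension by $\frac12\dim M$. By (B), a general fiber has dimension at least $r$. This gives (1).

By (B) again, each irreducible component of a general fiber is a single $T$-orbit. It meets the smooth locus of $M$, and $T$ acts by homeomorphisms. This gives (2).

Let $S_j$ be the closure of the support of the $j$-th cohomology sheaf of the cone of $\mathbb Q\to\mathrm{IC}_M$. It has dimension less than $2r-j$. It is defined topologically, so (4) applies to it. The cone therefore has no cohomology on $M_b$ in degrees $\ge 2r$, which gives (3). ∎

### 1.3. Mixed Hodge structures on tubes

Put $Y=X\times\mathbb C^*$. A *model* is a variety $\mathcal Y$, proper over the $t$-line $\mathbb C$, with a dense open embedding $j:Y\to\mathcal Y$ over $\mathbb C$. Its fiber over $0$ is denoted $\mathcal Y_0$. Any two models are dominated by a third.

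Let $\Omega\subset\hat A$ be closed. The tubes (3), with $O$ an open neighborhood of $\Omega$ in $\hat A$, generate a filter $\mathfrak F(\Omega)$ on $Y$. Let $\Omega_{\mathcal Y}\subset\mathcal Y_0$ be the intersection of their closures in $\mathcal Y$. An *envelope* of $\Omega$ is a locally closed algebraic subset $U\subset\mathcal Y_0$, in some model, which contains $\Omega_{\mathcal Y}$.

**Lemma 1.3.** *The filter $\mathfrak F(\Omega)$ is generated by the sets $N\cap Y$, where $N$ is a classical open neighborhood of an envelope of $\Omega$.*

*Proof.* The closures of the tubes are compact, and their intersection lies in $N$. So one of them lies in $N$, and $N\cap Y\in\mathfrak F(\Omega)$.

Conversely, fix $O\supset\Omega$ and $\epsilon$. The ultrafilters on $Y$ along which $t\to0$ form a compact space. On it we have the continuous maps $\sigma=\lim R^{-1}\cdot h(x)$, with values in $\hat A$, and $v$, with values in $[0,\infty]^{\mathcal O(X)}$. By (C), the compact sets $v(\sigma^{-1}\Omega)$ and $v(\sigma^{-1}(\hat A\smallsetminus O))$ are disjoint.

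Cover the first by finitely many boxes, each defined by finitely many inequalities
$$v(f)^a<e^c,\qquad a,c\in\mathbb Z,\ a\neq0.$$
Choose them so that the boxes defined by the corresponding weak inequalities miss the second set. Take a model on which all the functions $f^at^c$ that occur are morphisms to $\mathbb P^1$. Let $U\subset\mathcal Y_0$ be the Zariski open set where, for at least one box, all its functions are finite.

Along an ultrafilter containing $\mathfrak F(\Omega)$, the functions of some box all tend to $0$. Hence $U$ is an envelope. Along an ultrafilter converging to a point of $U$, the functions of some box are bounded. The weak inequalities then hold, so $\sigma\in O$ and the ultrafilter contains $\Theta(O,\epsilon)$. Thus $\Theta(O,\epsilon)\supset N\cap Y$ for some neighborhood $N$ of $U$. ∎

Let $F$ be one of $\mathbb Q_X$, $\mathrm{IC}_X$ or $\mathbb D=\omega_X[-4r](-2r)$, where $\omega_X$ is the dualizing complex. These are complexes of mixed Hodge modules on $X$, and we also pull them back to $Y$. There is a pairing $\mathrm{IC}_X\otimes\mathrm{IC}_X\to\mathbb D$, and $H^{4r}_c(X,\mathbb D)=\mathbb Q(-2r)$.

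For closed semialgebraic sets $\Omega'\subset\Omega\subset\hat A$, let $H^*(\Omega,\Omega';F)$ be the relative cohomology of the direct image of $F$ on $\hat A$. It is finite dimensional. We omit $F$ when $F=\mathrm{IC}_X$.

**Proposition 1.4.** *These groups carry mixed Hodge structures with the following properties.*

1. *Restriction maps, connecting maps of triples, and the maps induced by $\mathbb Q\to\mathrm{IC}$ are morphisms. So is the cup product of a relative class with a class on $\Omega$, for the pairings $\mathbb Q\otimes F\to F$ and $\mathrm{IC}\otimes\mathrm{IC}\to\mathbb D$.*
2. *The groups $H^*(\hat A;F)=H^*(X,F)$ and $H^*(\hat A,\infty;F)=H_c^*(X,F)$ have their usual structures.*
3. *The weights of $H^d(\Omega;\mathrm{IC})$ lie in $[0,2d]$.*

*Proof.* The map $(x,t)\mapsto(R^{-1}\cdot x,t)$ identifies $\Theta(O,\epsilon)$ with $M_O\times\{0<|t|<\epsilon\}$. It preserves $F$ by topological invariance. Sheaf cohomology of a subset of a metrizable space is the colimit over its neighborhoods. So Lemma 1.3 gives
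$$H^*(\Omega,\Omega';F)\otimes H^*(\mathbb C^*)=\varinjlim H^*(U,U';Rj_*F).\tag{5}$$
The colimit is filtered, and runs over models and pairs of envelopes $U\supset U'$ of $\Omega$ and $\Omega'$.

The terms are mixed Hodge structures and the transition maps are morphisms. The colimit is finite dimensional, so it is a mixed Hodge structure. The class of $dt/t$ has type $(1,1)$, and the cokernel of multiplication by it on (5) is $H^*(\Omega,\Omega';F)$. This defines the structure. Property (1) holds on each term of the colimit.

For (2), choose a compactification $\overline X$. Use the model $\overline X\times\mathbb C$ and the envelopes $\overline X\times0$ of $\hat A$ and $(\overline X\smallsetminus X)\times0$ of $\infty$. The corresponding terms of (5) map isomorphically to the colimit.

For (3), take a resolution $\pi:\mathcal Y'\to\mathcal Y$ such that the complement of $j':\pi^{-1}Y\to\mathcal Y'$ has simple normal crossings. Then $Rj_*\mathrm{IC}$ is a summand of $R\pi_*Rj'_*\mathbb Q$. The complex $Rj'_*\mathbb Q$ is an iterated extension of complexes $\mathbb Q_S(-i)[-i]$, with $S$ an intersection of $i$ boundary divisors. The claim follows because $H^e$ of any variety has weights in $[0,2e]$. ∎

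For $O\subset A$ open and semialgebraic, we define the Betti mixed Hodge structures by
$$IH_c^*(M_O)=H^*(\hat A,\hat A\smallsetminus O),\qquad IH^*(M_O)=\varprojlim_{\Omega\subset O}H^*(\Omega),\qquad K_b^*=H^*(\{b\}).$$
We treat $H^*(M_O,\mathbb Q)$ likewise. From now on, weights refer to these structures. Exhausting $O$ by relatively compact open sets, we see from (1) and (2) that the perfect pairing
$$IH^d(M_O)\otimes IH_c^{4r-d}(M_O)\to H_c^{4r}(X,\mathbb D)=\mathbb Q(-2r)\tag{6}$$
is a morphism of mixed Hodge structures.

**Lemma 1.5.**

1. *The weights of $K_b^d$ are constant along each stratum. If $\Omega\smallsetminus\Omega'$ is an open $e$-cell inside a stratum and contains $b$, then $H^{d+e}(\Omega,\Omega')\cong K_b^d$ as mixed Hodge structures.*
2. *For general $b\in h(M)$, the group $H^1(M_b,\mathbb Q)$ is pure of weight $2$.*

*Proof.* (1) Restriction from a small closed cube in a stratum to any of its points is an isomorphism. For the second assertion, excision reduces us to such a cube relative to its boundary. A connecting map and an excision identify this group with that of a face relative to its boundary, one degree lower. Now induct on $e$.

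(2) By Lemma 1.2(2), we have $H^*(M_b,\mathbb Q)=K_b^*$. Let $O$ be a small ball about $b$. By (1), $K_b^{2r}\cong IH_c^{4r}(M_O)$. This is dual to $IH^0(M_O)$ under (6), so it is pure of weight $4r$.

The weights of $H^1(M_b)$ are at most $2$. Since $M_b$ is a disjoint union of $2r$-tori, any nonzero $u\in H^1(M_b)$ has a nonzero product with $2r-1$ further classes of degree one. If $u\in W_1$, this product lies in $W_{4r-1}=0$, a contradiction. ∎

### 1.4. The perverse filtration as a kernel

Let $O\subset A$ be open and semialgebraic. Choose a locally finite triangulation of $O$ by semialgebraic simplices, compatible with the strata.

**Lemma 1.6.** *For each $q\in\mathbb Z$ there is a subcomplex $Q_q$ of the barycentric subdivision such that $\dim_{\mathbb R}(Q_q\cap Z)\le\dim Z+q$ for every stratum $Z$ meeting it, and*
$$P_kIH^d(M_O)=\ker\big(H^d(O,K)\to H^d(Q_q,K)\big)\quad\text{for }d=k+q+r+1.$$
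*The same formula holds with compact supports.*

*Proof.* Choose $S\subset\mathbb Z_{\ge0}$ such that
$$|S\cap[0,2m]|=\min\{\max\{m+q+1,0\},\,2m+1\}\quad\text{for all }m\ge0.$$
Let $Q=Q_q$ be the full subcomplex spanned by the barycenters of the simplices whose dimension is in $S$. Let $Q'$ be the full subcomplex on the other barycenters. Counting vertices, we see that $Q$ and $Q'$ meet a stratum of dimension $m$ in real dimension at most $m+q$ and $m-q-1$ respectively. A negative bound means an empty intersection.

Let $\mathcal P$ be a perverse sheaf constructible for the stratification. The sheaf $\mathcal H^i\mathcal P$ is supported on strata of dimension at most $-i$. Hence, with or without compact supports,
$$H^j(Q,\mathcal P)=0\ \ (j>q),\qquad H^j(Q',\mathcal P)=0\ \ (j\ge-q).$$

The set $O\smallsetminus Q'$ is the open star of $Q$, so it has the same cohomology as $Q$ with coefficients in $\mathcal P$. The same holds with $Q$ and $Q'$ exchanged. By Verdier duality, $H^j(O,Q;\mathcal P)$ is the dual of $H_c^{-j}(Q',\mathcal P^\vee)$, and the dual of $H^j_c(O\smallsetminus Q,\mathcal P)$ is $H^{-j}(Q',\mathcal P^\vee)$. Both vanish for $j\le q$.

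So restriction from $O$ to $Q$ is injective in degrees $j\le q$ and zero in degrees $j>q$, with either kind of support. Apply this to the summands of $K\cong\bigoplus_i{}^{\mathfrak p}\mathcal H^i(K)[-i]$. ∎

The theorem will follow from this estimate for a stratum $Z$:
$$K_b^d\text{ has weights}\ \ge2(d+\dim Z-r)\quad\text{for all }b\in Z\text{ and all }d.\tag{$*_Z$}$$

**Lemma 1.7.** *Suppose that $(*_Z)$ holds for all strata meeting $Q_q$, and let $d=k+q+r+1$. Then $W_{2k+1}\subset P_k$ on $IH^d(M_O)$ and on $IH^d_c(M_O)$.*

*Proof.* Let $\Omega'\subset\Omega$ be finite subcomplexes of $Q_q$, and attach the cells one at a time. By Lemma 1.5(1), an $e$-cell in a stratum $Z$ contributes to $H^d(\Omega,\Omega')$ a subquotient of $K_b^{d-e}$. Its weights are at least
$$2(d-e+\dim Z-r)\ge2(d-q-r)=2k+2.$$
Thus $W_{2k+1}H^d(\Omega,\Omega')=0$. Now $H^d(Q_q,K)$ is an inverse limit of such groups, and $H_c^d(Q_q,K)$ is a direct limit of them. So $W_{2k+1}$ restricts to zero on $Q_q$, and Lemma 1.6 applies. ∎

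### 1.5. Weights on the supports

Let $Z\subset h(M)$ be a stratum of dimension $m$, let $b\in Z$ be general, and let $O$ be a small ball about $b$. Then $IH^*(M_O)=K_b^*$. Put
$$L^d=P_{d+m-r}K_b^d,\qquad L=\bigoplus_dL^d.$$
By the support conditions for intersection complexes, $L$ is the stalk of the part of $K$ with strict support $\overline Z$. For the same reason, $L^d$ is the image of the restriction map
$$\rho:IH_c^{d+2m}(M_O)\to H_c^{d+2m}(O\cap Z,K)\cong K_b^d.$$
By Lemma 1.5(1), $\rho$ is a morphism, so $L$ is a mixed Hodge substructure of $K_b^*$.

**Proposition 1.8.** *The weights of $L^d$ are at least $2(d+m-r)$.*

*Proof.* Put $\delta=r-m$. The self-duality of $K$ induces perfect pairings
$$L^d\times L^{4r-2m-d}\to\mathbb Q,\qquad\langle\rho(x),y\rangle=\int x\cup y.$$
By Lemma 1.2, $L^d=0$ for $d>2r$. So $L$ is concentrated in degrees $[2\delta,2\delta+2m]$.

*The lowest degree.* For the moment, use the Hodge theory of the algebraic map $h$. Relative hard Lefschetz gives $\ell^m:L^{2\delta}\cong L^{2r}$, and $L^{2\delta}$ is primitive. By [Sa1, Théorème 5.3.1], the form $\pm\langle y,\ell^my'\rangle$ polarizes its Hodge structure. By Lemma 1.2, $L^{2r}$ is a subquotient of $H^{2r}(M_b,\mathbb Q)$, which has type $(r,r)$. So $L^{2\delta}$ has type $(\delta,\delta)$, and the form is **definite**.

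Return to Betti weights, and let $0\ne y\in W_aL^{2\delta}$. By strictness, $y=\rho(x)$ with $x\in W_a$. We have $\ell\in H^2(X)=W_4H^2(X)$, and definiteness gives $\int x\cup\ell^m\cup y\neq0$. By (6), $2a+4m\ge4r$. Thus $L^{2\delta}$ has weights at least $2\delta$.

*The other degrees.* Let $I\subset H^1=H^1(M_O,\mathbb Q)$ consist of the classes that vanish on all general fibers over $O\cap h(M)$. By Lemma 1.5(2), $H^1/I$ is pure of weight $2$. We claim that $I\cdot L=0$, and that $L$ is generated from $L^{2\delta}$ by multiplication by $H^1$. These assertions are topological, so we may check them on each connected component of $M_O$.

The action in (B) gives, for $\xi\in H_1(T,\mathbb Q)$, slant product operators $\iota_\xi$ of degree $-1$ on ordinary and intersection cohomology, with either support. They anticommute and satisfy the Leibniz rule. Since $T$ preserves the fibers, they commute with $\rho$ up to sign. So they preserve $L$, as does multiplication by $H^1$.

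The constant $\iota_\xi\iota_{\xi'}\ell$ can be computed on any orbit. One orbit is a real torus which is a projective variety of dimension $e\ge m$, and $\ell^e\ne0$ on it. So this alternating form has rank at least $2m$. Hence there are $\xi_1,\dots,\xi_{2m}$ and $u_1,\dots,u_{2m}\in H^1$ with $\iota_{\xi_i}u_j=\delta_{ij}$. These operators satisfy the Clifford relations, and therefore
$$L=\Lambda(u_1,\dots,u_{2m})\otimes L',\qquad L'=L\cap\bigcap_i\ker\iota_{\xi_i}.$$
The range of degrees of $L$ forces $L'=L^{2\delta}$. This proves generation.

If $u\in I$, the constants $\iota_{\xi_i}u$ vanish, as one sees on a general fiber. Multiplication by $u$ then preserves $L'$. It raises degrees, so it kills $L'$, and hence $L$.

We thus have surjective morphisms $(H^1/I)^{\otimes j}\otimes L^{2\delta}\to L^{2\delta+j}$. So $L^{2\delta+j}$ has weights at least $2\delta+2j$, as required. ∎

### 1.6. Proof of Theorem 1.1

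We prove $(*_Z)$ by descending induction on $m=\dim Z$. It is vacuous for strata outside $h(M)$. Otherwise take $b$ and $O$ as in Section 1.5, and put $q=-m-1$. Then $Q_q$ meets only strata of dimension greater than $m$. Lemma 1.7 gives
$$W_{2(d+m-r)+1}K_b^d\subset L^d.$$
Together with Proposition 1.8 and Lemma 1.5(1), this proves $(*_Z)$.

Now let $O$ be any semialgebraic open set. Lemma 1.7 gives $W_{2k+1}\subset P_k$ for all $k$, with either support. Under (6), the annihilator of $P_k$ is $P_{2r-k-1}$, and the annihilator of $W_{2k}$ is $W_{2(2r-k-1)+1}$. Taking annihilators yields $P_k\subset W_{2k}$. Hence $P_k=W_{2k}=W_{2k+1}$. Small balls give the statement for fibers, and $O=A$ gives the global one. ∎

## 2. Harmonic bundles with large Higgs fields

### 2.1. Overview

We verify (C) for every type. We may assume $D\neq\emptyset$, by adding a point with weight zero and residue zero.

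By [Si1], polystable parabolic Higgs bundles of degree zero are exactly those that underlie tame harmonic bundles, and the same holds for filtered local systems. The filtrations record the growth of the metric and commute with exterior powers. The local data correspond by (1), with equal Jordan types. This defines the bijection $\Psi$. The flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is the Chern connection.

We use two forms of Simpson's main estimate. Write $\theta=f\,dz$ locally.

**(E1)** If the eigenvalues of $f$ are bounded by $R\ge1$ on a disc, then $|f|\le cR$ on a smaller disc. The constant depends only on the discs and the rank ([Si2, Lemma 2.7], [Mo2, Section 2]).

**(E2)** Near a puncture, the curvature of $\nabla$ is at most $c|z|^{-2}(\log|z|)^{-2}$. The bound is uniform when the type is fixed and the characteristic polynomial stays bounded ([Si1, Theorem 1], with the constants tracked in [Mo1, Chapter 7]).

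By Uhlenbeck compactness and elliptic regularity, harmonic bundles with locally uniformly bounded Higgs fields have a subsequence that converges smoothly on compact sets, up to unitary gauge.

### 2.2. Harmonic norms

Let $V$ be a local system on $C^\circ$ over a nonarchimedean valued field. A *harmonic norm* is a family of norms on the fibers $V_y$, for $y$ outside a finite set $D'\supset D$, with two properties.

- Locally there are a flat basis $e_i$, called *adapted*, and harmonic functions $\phi_i$ such that $\|\sum c_ie_i\|_y=\max_i|c_i|e^{\phi_i(y)}$.
- Near $D'$ we have $|d\phi_i|=O(|z|^{-1+\epsilon})$ for some $\epsilon>0$.

Harmonic norms pass to direct sums, Hom, exterior powers and extensions of the valued field.

**Lemma 2.1.** *If two local systems with harmonic norms have isomorphic semisimplifications, then their multisets $\{d\phi_i\}$ agree.*

*Proof.* Let $w=\sum c_ie_i$ locally generate a sub-local system of rank one, and put $\psi=\log\|w\|$. Then $\psi$ is a maximum of harmonic functions, so $\Delta\psi$ is a positive measure on $C\smallsetminus D'$. The form $d\psi$ is single valued and is $O(|z|^{-1+\epsilon})$. Integration against cutoff functions shows that $\Delta\psi$ has total mass zero. So $\psi$ is harmonic.

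It follows that on a disc, one term $|c_i|e^{\phi_i}$ realizes the maximum everywhere. If $w$ is a global section, then $\psi$ is also bounded, and hence constant.

Let $V'\subset V$ have rank $k$, and apply this to $\det V'\subset\Lambda^kV$. One Plücker term, indexed by a set $J$, dominates on the disc. So $V'$ has a basis
$$e_i+\sum_{l\notin J}a_{il}e_l\quad(i\in J),\qquad\text{with }\|a_{il}e_l\|\le\|e_i\|.$$
Substituting these vectors for the $e_i$ gives an adapted basis with the same $\phi_i$. Thus $V'$ and $V/V'$ inherit harmonic norms, which share out the $d\phi_i$ between them. We may therefore assume that the two norms live on the same local system.

Let $g$ be the identity map from the first norm to the second. Each $\Lambda^kg$ is a global section of a Hom system, so each $\|\Lambda^kg\|$ is constant. In adapted bases, one entry, say $|g_{11}|e^{\phi'_1-\phi_1}$, equals $\|g\|$ on the disc. Hence $d\phi_1=d\phi_1'$.

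Row and column elimination with this pivot keeps both bases adapted, and gives $g=g_{11}\oplus g'$. Since $\|\Lambda^{k+1}g\|=\|g\|\,\|\Lambda^kg'\|$, all $\|\Lambda^kg'\|$ are constant on the disc. We conclude by induction on the size of the matrix. ∎

### 2.3. Limits of harmonic bundles

**Lemma 2.2.** *In the situation of (E1), we have $|\nabla f|+|[f,f^*]|=o(R^2)$ as $R\to\infty$, uniformly on a smaller disc and over all such harmonic bundles.*

*Proof.* Otherwise, rescale the coordinate by $R$ about a sequence of points where the estimate fails. By (E1), a subsequence converges to a harmonic bundle on $\mathbb C$ with $f$ bounded and with $|\nabla f|+|[f,f^*]|\neq0$ at the origin. Hitchin's equation expresses $\Delta|f|^2$ as a positive combination of $|\nabla f|^2$ and $|[f,f^*]|^2$. But a bounded subharmonic function on $\mathbb C$ is constant. ∎

Consider an ultrafilter of pairs $(x_j,R_j)\in M(\tau)\times\mathbb R_{>0}$ with $R_j\to\infty$ and $R_j^{-1}\cdot h(x_j)\to b\in A$. Choose harmonic metrics.

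For families of complex numbers put $|(c_j)|=\lim|c_j|^{1/R_j}$. The families of finite absolute value, modulo those of absolute value zero, form a nonarchimedean field $\mathbb K$. Do the same with families of flat sections, using $\|(w_j)\|_y=\lim|w_j(y)|^{1/R_j}$. By (E1), finiteness and vanishing do not depend on $y$. We obtain a $\mathbb K$-local system $V$ of rank $n$ with a norm on each fiber.

**Proposition 2.3.** *These norms form a harmonic norm, with $d\phi_i=-2\,\mathrm{Re}\,\omega_i$. Here the one-forms $\omega_i$ are the roots of the characteristic polynomial $b$.*

*Proof.* The rescaled residue eigenvalues tend to zero, so $\omega_i=O(|z|^{-1+1/n})\,dz$ near $D$. This gives the growth condition.

Let $y_0\in C^\circ$ be a point where the number of distinct $\omega_i$ is maximal. Near $y_0$, choose primitives $\phi_i$ of $-2\,\mathrm{Re}\,\omega_i$. Choose a short straight segment from $y_-$ to $y_+$, with midpoint $y_0$, along which distinct forms $d\phi_i$ take distinct values. Order the $\phi_i$ by decreasing slope and normalize $\phi_i(y_-)=0$. For $y$ close to $y_0$, the slopes have the same order along the broken line $y_-\to y\to y_+$.

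Along such a path, in a $\nabla$-parallel unitary frame, flat sections satisfy $w'=R_jS_jw$ with $S_j$ Hermitian. By Lemma 2.2, $f/R_j$ is asymptotically normal. So the eigenvalues of $S_j$ converge uniformly to the slopes $a_1\ge\dots\ge a_n$ of the $\phi_i$. For $0\neq w\in\Lambda^kV$ we get
$$a_{n-k+1}+\dots+a_n\le(\log\|w\|)'\le a_1+\dots+a_k.\tag{7}$$

On the straight segment the upper bound is attained. Indeed, let $\Pi_j$ be the spectral projector of $S_j$ on $\Lambda^k$ for the eigenvalues near $a_1+\dots+a_k$. These are separated from the others by a uniform gap, and Lemma 2.2 gives $|\Pi_j'|=o(R_j)$. So the cone $|(1-\Pi_j)w|\le|\Pi_jw|$ is forward invariant when $R_j$ is large. Inside it,
$$(\log|\Pi_jw|)'\ge R_j(a_1+\dots+a_k-o(1)).$$
Hence transport from $y_-$ to $y_+$ has singular values $\exp(R_j\phi_i(y_+)+o(R_j))$.

Let $e_i\in V$ be the limits of the singular vectors, orthonormal at $y_-$. Put
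$$w_k=e_1\wedge\dots\wedge e_k,\qquad w_k^-=e_k\wedge\dots\wedge e_n.$$
Between $y_-$ and $y_+$, the vector $w_k$ has the largest growth allowed by (7), and $w_k^-$ has the smallest. So equality holds along each broken line:
$$\log\|w_k\|_y=\sum_{i\le k}\phi_i(y),\qquad\log\|w_k^-\|_y=\sum_{i\ge k}\phi_i(y).$$
The natural map $\Lambda^kV\otimes\Lambda^{n-k+1}V\to V\otimes\Lambda^nV$ has norm at most one and sends $w_k\otimes w_k^-$ to $\pm e_k\otimes w_n$. Therefore $\|e_k\|_y\le e^{\phi_k(y)}$. Since $\|w_n\|_y=\prod_ie^{\phi_i(y)}$, Cramer's rule and the ultrametric inequality show that the basis $e_i$ is adapted near $y_0$. ∎

Let $\mathrm{tr}_\gamma\in\mathcal O(X(\tau))$ be the trace of the monodromy along $\gamma\in\pi_1(C^\circ)$.

**Proposition 2.4.** *Along any ultrafilter with $R_j\to\infty$, the limit of $R_j^{-1}\cdot h(x_j)$ in $\hat A$ depends only on the numbers $v(\mathrm{tr}_\gamma)$. It is $0$ if they are all at most $1$. In particular (C) holds.*

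*Proof.* First suppose that the limit $b$ is finite. Then the $v(\mathrm{tr}_\gamma)$ are finite, being the absolute values of the traces of $V$.

Here and in the statement, "the numbers $v(\mathrm{tr}_\gamma)$" is shorthand for the restriction of $v$ to the ring $\mathcal T$ generated by the traces. Finiteness of $v$ on $\mathcal T$, and the bound $v\le1$, can be checked on the traces themselves.

Suppose two ultrafilters with finite limits $b,b'$ give the same $v$ on $\mathcal T$. Then the valued field $\mathrm{Frac}(\mathcal T/\{v=0\})$ embeds isometrically in both fields $\mathbb K,\mathbb K'$. Embed these in a common valued extension over it. There $V$ and $V'$ have the same traces, hence the same semisimplification. Lemma 2.1 and Proposition 2.3 give $b=b'$.

Suppose that $b$ is finite and all traces have absolute value at most $1$. The trace form is nondegenerate on the algebra spanned by the monodromy of the semisimplification of $V$, so this monodromy is bounded. Over a spherically complete extension it preserves a norm with an orthogonal basis. That is a harmonic norm with constant $\phi_i$, so $b=0$.

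Finally suppose that the limit is $\infty$. Choose $R'_j$ with $R_j'/R_j\to\infty$ such that $(R'_j)^{-1}\cdot h(x_j)$ has a finite nonzero limit. If all $v(\mathrm{tr}_\gamma)$ were finite, they would be at most $1$ at the new scale, contradicting the previous paragraph. So the limit is $\infty$ exactly when some $v(\mathrm{tr}_\gamma)$ is infinite. ∎

### 2.4. The homeomorphism

Versions of the next statement are in [BGM, Theorem 7.10] and, for unipotent monodromy, [BBT]. We need it with orbit closures and strictly semistable points, so we include a proof. It follows the pattern of [Si3].

**Proposition 2.5.** *The map $\Psi:M(\tau)\to X(\tau)$ is a homeomorphism.*

*Proof.* If $\Psi(x_j)$ stays in a compact set, then $h(x_j)$ is bounded. Otherwise we could rescale to a nonzero limit, contradicting Proposition 2.4. So it suffices to prove the following: if $h(x_j)$ is bounded, then a subsequence converges in both moduli spaces, to points defined by one harmonic bundle.

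By (E1), we may assume that the harmonic bundles $E_j$ converge on $C^\circ$ to a harmonic bundle $E$. It is tame, since the characteristic polynomials converge.

*Higgs bundles.* For $a\in\mathbb R^D$, let $E_{j,a}$ be the bundle on $C$ of sections that are $O(|z|^{a_p-\epsilon})$ at each $p$, for all $\epsilon>0$. By (E2), there is a constant $N$, independent of $j$, such that
$$\log|w|-a_p\log|z|-N\log(-\log|z|)$$
is subharmonic near $p$ for every holomorphic section $w$ of $E_{j,a}$. This function is at most $-\epsilon\log|z|+O(1)$ for every $\epsilon>0$. So it is bounded by its maximum on a fixed circle about $p$.

Take bases of $H^0(E_{j,a})$ that are orthonormal in $L^2$ of a large compact subset of $C^\circ$. By this bound, they subconverge to orthonormal sections of $E_a$. Semistable objects of type $\tau$ form a bounded family, so for $a\ll0$ all these bundles are globally generated and have no $H^1$. Hence $\deg E_a\ge\deg E_{j,a}$.

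The average of $\deg E_a$ over a unit cube of indices is the parabolic degree, up to a universal constant. All the parabolic degrees are zero. So $\deg E_a=\deg E_{j,a}$ for almost all $a$, and then for all $a$ by one-sided continuity. Thus $E$ has the prescribed weights, and the bases converge to bases.

Any limit of the quotients $H^0(E_{j,a})\otimes\mathcal O\to E_{j,a}$ in the Quot scheme agrees with $E_a$ generically. It has the same degree, so it equals $E_a$. The flags are images of the convergent subspaces $H^0(E_{j,a'})$, $a'\ge a$, so they converge. The Higgs fields converge across $D$ by Cauchy's formula. The residue condition is closed, so $x_j\to[E]$ in $M(\tau)$.

*Local systems.* The monodromy representations converge, and we may assume that the flags converge. By (1), $E$ has the same Betti weights as $E_j$.

Let $w_j$ span the determinant of a $k$-dimensional step of the filtration at $p$, normalized at a base point. Let $B$ be the sum of the $k$ largest weights. The monodromy multiplies $w_j$ by a fixed scalar. So $\log|w_j|-c\arg z-B\log|z|$ is single valued for a fixed constant $c$. It is subharmonic, since $w_j$ is a flat section of a harmonic bundle. As above, it is bounded by its maximum on a fixed circle.

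The limit of $w_j$ therefore has weight at least $B$ in the $k$-th exterior power of the filtered local system of $E$. Only the determinant of the $k$-dimensional step has this weight. So the limit flags are those of $E$. ∎

## 3. Parabolic Higgs bundles and the $P=W$ conjecture

### 3.1. Overview

The proof has four steps.

1. We verify (B) when the residues are nilpotent.
2. We deduce Theorem 0.2.
3. We deform arbitrary residues to nilpotent ones, after perturbing the weights so that the family is locally trivial.
4. We transport (C) and the perverse filtration along this family, and deduce Theorem 0.1.

### 3.2. Step 1: torus actions

**Proposition 3.1.** *If all $\lambda$ vanish, then every irreducible component $M$ of $M(\tau)$ satisfies (B).*

*Proof.* Let $\Sigma_b\subset\mathrm{Tot}\,K_C(D)$ be the spectral curve, and let $\tilde\Sigma_b$ be the normalization of its reduction. Points of $M(\tau)_b$ are filtered sheaves on $\Sigma_b$. Tensoring by an element of $\mathrm{Pic}^0(\Sigma_b)$ preserves the local data and the degrees of all subobjects. So this group acts algebraically on $M(\tau)_b$.

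Its maximal compact subgroup is the torus $T=H^1(\Sigma_b,\mathbb R)/H^1(\Sigma_b,\mathbb Z)$ of flat unitary line bundles. These extend to the family of spectral curves over a neighborhood $O$ of $b$. So $T$ acts continuously on $M(\tau)_O$. Being connected, it preserves $M_O$ and each irreducible component of $M_b$.

Such a component is then stable under the Zariski closure $P$ of $T$, and so contains a closed $P$-orbit. This orbit is a compact quotient group of $P$, so $T$ acts transitively on it.

Suppose that a line bundle fixes a polystable sheaf. Pull back to a component of $\tilde\Sigma_b$, remove torsion, and take determinants. We find that the line bundle has order at most $n$ on that component. So stabilizers have finite image in $\mathrm{Pic}^0(\tilde\Sigma_b)$, onto which $T$ surjects. The orbit therefore has dimension at least $h^0(K_{\tilde\Sigma_b})$.

It remains to prove that $\dim Z\le h^0(K_{\tilde\Sigma_b})$ for general $b\in Z$. Over a smooth dense open subset of $Z$, the curves $\tilde\Sigma_b$ form a smooth family. Near a puncture the tautological one-form on its total space is $\vartheta=y\,dz/z$. Since the residues are nilpotent, $y$ vanishes wherever $z$ does. So $\vartheta$ is holomorphic.

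Contraction with $d\vartheta$ gives a linear map $T_bZ\to H^0(K_{\tilde\Sigma_b})$. Away from branch points and punctures, it sends a tangent vector to the derivatives of the roots of the characteristic polynomial. These derivatives determine the tangent vector, so the map is injective. ∎

### 3.3. Step 2: the local theorem

*Proof of Theorem 0.2.* The group $\mathbb C^*$ acts on $M$, and $X$ is affine. Conditions (A), (B) and (C) are given by Propositions 2.5, 3.1 and 2.4. Apply Theorem 1.1. ∎

### 3.4. Step 3: deforming the residues

Let $\tau$ be arbitrary. Choose a small, very general $\epsilon\in\mathbb C$. For $s\in\mathbb C$, let $\tau_s$ be the type obtained by replacing each pair $(\alpha,\lambda)$ with
$$(\alpha',s\lambda),\qquad\alpha'=\alpha+\mathrm{Re}(\epsilon\lambda),$$
and keeping the partitions. Weights are read modulo $\mathbb Z$, with the usual shift of lattices. At each puncture, different pairs now have different weights.

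There is an isomorphism $M(\tau)\cong M(\tau_1)$ over $A$, which refines the flags by the generalized eigenspaces of the graded residue. Indeed, this changes the parabolic degree of a Higgs subbundle $E'$ by $\mathrm{Re}\big(\epsilon\sum_p\mathrm{res}_p\,\mathrm{tr}\,\theta|_{E'}\big)$, which is zero by the residue theorem.

Let $\mathcal N$ be the moduli space with weights $\alpha'$ and no condition on the graded residues. The spaces $M(\tau_s)$ are the fibers of a closed reduced subvariety $\mathcal M'\subset\mathcal N\times\mathbb C$. The group $\mathbb C^*$ acts on it by scaling $\theta$ and $s$.

**Lemma 3.2.** *Near each point of $\mathcal M'$ there is an algebraic vector field $\zeta$ with $\zeta(s)=1$. In particular, $s:\mathcal M'\to\mathbb C$ is analytically locally trivial on the source.*

*Proof.* For $s\ne0$, divide the generator of the $\mathbb C^*$-action by $s$.

Let $x=\bigoplus E_i^{\oplus m_i}$ be a polystable point with $s=0$. Let $\mathbf d_i$ be the vector of dimensions of the graded pieces of $E_i$. View $\lambda$ as a vector with the same index set. Each $E_i$ has parabolic degree zero. Since $\epsilon$ is very general, this forces $\lambda\cdot\mathbf d_i=0$. So $\lambda=\sum c_\chi\chi$ for some integer vectors $\chi$ orthogonal to all the $\mathbf d_i$.

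For each such $\chi$, the group $\mathrm{Aut}(x)=\prod\mathrm{GL}_{m_i}$ acts trivially on the line $\bigotimes\det(\mathrm{gr})^\chi$. By reductivity, the corresponding line bundle on the moduli stack has a nowhere vanishing section $f_\chi$ over an affine neighborhood $U\subset\mathcal N$ of $x$.

Now trivialize the graded pieces, and let $H$ be the product of general linear groups that changes the trivializations. The resulting stack of Higgs bundles is the cotangent stack of the stack of parabolic bundles with such trivializations. The moment map for $H$ is the graded residue; compare [LM]. So its ring $S$ of functions over $U$ is a Poisson algebra, with $S^H=\mathcal O(U)$.

The $f_\chi$ are units of $S$ with character $\chi$. Hence the derivation $f_\chi^{-1}\{f_\chi,-\}$ is $H$-invariant. With the appropriate sign of the bracket, it sends the graded residue to the constant central element $\chi$. Therefore
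$$\zeta=\partial_s+\sum_\chi c_\chi f_\chi^{-1}\{f_\chi,-\}$$
kills all entries of $\mathrm{gr}\,\mathrm{res}\,\theta-s\lambda$. The equations of $\mathcal M'$ say that these matrices lie in fixed nilpotent orbit closures. So $\zeta$ preserves the ideal they generate, its invariant part, and the radical of that. Thus $\zeta$ descends to $\mathcal M'$. ∎

**Proposition 3.3.** *There is a homeomorphism $\Phi:M(\tau_0)\to M(\tau_1)$ with the following properties.*

1. *Along any ultrafilter with $R\to\infty$, the points $R^{-1}\cdot h(x)$ and $R^{-1}\cdot h(\Phi x)$ have the same limit in $\hat A$.*
2. *On each irreducible component, $\Phi$ preserves the perverse filtration of $IH^*$.*

*Proof.* Let $\nu$ be a function on $A\times\mathbb C$ which is homogeneous of degree one for $\mathbb R_{>0}$, and smooth and positive away from the origin. Its pullback to $\mathcal M'$ is proper.

A partition of unity and Lemma 3.2 give a lift of $\partial/\partial\,\mathrm{Re}\,s$ to $\mathcal M'$. Locally it is the real part of a combination of holomorphic vector fields with smooth coefficients, so it has a local flow on $\mathcal M'$. Extend its values on $\{\nu=1\}$ homogeneously and patch. We may then assume that it is homogeneous of degree $-1$ on $\{\nu\ge1\}$. The derivative of $\nu$ along it is bounded, so the flow is complete. Let $\Phi$ be the time one map.

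(1) The difference $\nu(\Phi x)-\nu(x)$ is bounded. This settles the cases where $\nu(x)/R$ tends to $0$ or $\infty$. In the remaining case, homogeneity shows that $R^{-1}\cdot\Phi x$ is obtained from $R^{-1}\cdot x$ by flowing along the homogeneous field for time $1/R$. This takes place in a fixed compact subset of $\{\nu>0\}$, so the limits agree.

(2) The flow preserves irreducible components. Let $\mathcal M$ be one of them, with fibers $M_s$, and write $R(h,s)_*\mathrm{IC}_{\mathcal M}=\bigoplus\mathcal P^i[-i]$ with $\mathcal P^i$ perverse. By local triviality and properness, this complex restricts to $Rh_*\mathrm{IC}_{M_s}$ on $A\times\{s\}$, and it has no vanishing cycles there. So each $\mathcal P^i|_{A\times\{s\}}[-1]$ is perverse.

The restriction $IH^*(\mathcal M)\to IH^*(M_0)$ is an isomorphism, since the contracting action identifies both groups with the stalk at the origin. The flow over $[0,1]$ shows that restriction to $M_1$ differs from it by $\Phi^*$. So both restrictions are isomorphisms, and both respect the decomposition indexed by $i$. This proves (2). ∎

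### 3.5. Step 4: the $P=W$ conjecture

*Proof of Theorem 0.1.* Put $M_0=\Phi^{-1}(M)$. It is an irreducible component of $M(\tau_0)$, whose residues are nilpotent. So it satisfies (A) and (B), by Propositions 2.5 and 3.1 applied to $\tau_0$. The homeomorphism $\Psi\Phi:M_0\to X$ satisfies (C), by Proposition 2.4 applied to $\tau$ and Proposition 3.3(1).

Theorem 1.1 now identifies $W_{2k}IH^*(X)$ and $W_{2k+1}IH^*(X)$ with $P_kIH^*(M_0)$. By Proposition 3.3(2), this is $P_kIH^*(M)$. ∎

### 3.6. Applications: curious hard Lefschetz and other groups

Relative hard Lefschetz and Theorem 0.1 give the following.

**Corollary 3.4.** *Let $X$ be an irreducible component of any $X(\tau)$, of dimension $2r$. Then $IH^*(X)$ has only even weights, and for $k\ge 0$ there are isomorphisms*
$$\ell^k:\mathrm{Gr}^W_{2r-2k}IH^d(X)\xrightarrow{\ \sim\ }\mathrm{Gr}^W_{2r+2k}IH^{d+2k}(X).$$

**Corollary 3.5.** *Theorem 0.1 also holds for the moduli spaces $M^{\det}\subset M(\tau)$ and $X^{\det}\subset X(\tau)$ of objects with a fixed determinant.*

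*Proof.* Tensor product gives finite étale covers
$$M^{\det}\times T^*\mathrm{Pic}^0(C)\to M(\tau),\qquad X^{\det}\times(\mathbb C^*)^{2g}\to X(\tau),$$
which correspond under $\Psi$. Conditions (A), (B) and (C) pass to the components of finite étale covers, after replacing $T$ by an isogenous torus. So does Proposition 3.3: the inclusion $M(\tau_1)\subset\mathcal M'$ is a homotopy equivalence, so covers extend to $\mathcal M'$. Hence $P=W$ holds for these products. Their Hitchin maps are product maps, up to an isomorphism of the base. The Künneth formula gives the claim. ∎

**Theorem 3.6.** *Let $G$ be a connected reductive group and $C$ a compact curve of genus at least two. Let $X$ be an irreducible component of $\mathrm{Hom}(\pi_1C,G)/\!\!/G$, and $M$ the corresponding moduli space of $G$-Higgs bundles. Then the conclusion of Theorem 0.2 holds for the $G$-Hitchin map $h:M\to A$.*

*Proof.* The homeomorphism $X\cong M$ of [Si3, Section 9] gives (A).

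The invariant polynomials on $\mathrm{Lie}\,G$ are generated by traces of powers in representations. So $A$ embeds equivariantly, as a closed subvariety, in a finite product of Hitchin bases of general linear groups. Proposition 2.4 for the associated bundles gives (C).

By [dCFFM, Theorem A], $h$ is a $\delta$-regular weak abelian fibration. This means in particular that a smooth commutative group scheme $P\to A$ with connected fibers acts on $M$ with affine stabilizers. Moreover, at a general point $b$ of any irreducible subvariety $Z$, the abelian part of $P_b$ has dimension at least $\dim Z$.

The kernel of $\exp:\mathrm{Lie}\,P\to P$ is étale over $A$. So the action of the maximal compact torus of $P_b$ extends over a neighborhood of $b$. The closed orbit argument of Proposition 3.1 gives (B), and Theorem 1.1 applies. ∎
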